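\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Uniform Regularity of Area-Minimizing Hypersurfaces\\ in Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish a regularity theory, uniform in the period, for area-minimizing boundaries of an arbitrary smooth periodic metric on $\R^n$, $n\ge 2$. A minimizer that is close to a hyperplane, or to any Lipschitz graph, is Lipschitz down to the scale of the period and is ordered with its lattice translates in a cone of directions. Every minimizer in a ball of radius $R$ is regular in this sense at scale $r$, outside $C(R/r)^{n-2}$ balls of radius $r$. We deduce a Bernstein theorem for asymptotically flat minimizers and partial regularity for the homogenized problem. The homogenized integrand, the stable norm, is in general neither differentiable nor uniformly convex. We prove that its modulus of convexity is at least $e^{-C/\theta}$, that this is sharp, and that it suffices for regularity.
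\end{abstract}

\section{Introduction}

Let $g=(g_{ij}(x))$ be a smooth Riemannian metric on $\R^n$, $n\ge 2$, such that
\begin{equation}\label{periodic}
g(x+k)=g(x)\quad\text{for } x\in\R^n,\ k\in\Z^n .
\end{equation}
The $g$-perimeter of a set $E$ in an open set $U$ is
\begin{equation}\label{perimeter}
\mu_E(U)=\int_{U\cap\partial^*E}F(x,\nu_E)\,d\mathcal H^{n-1},
\qquad F(x,p)=\big(\det g(x)\; g^{ij}(x)p_ip_j\big)^{1/2}.
\end{equation}
Normals, balls, distances and volumes are always Euclidean. We call $E$ a \emph{minimizer} in $U$ if $\mu_E(V)\le\mu_{E'}(V)$ whenever $V$ is open and $E\triangle E'\Subset V\Subset U$. At large scales the energy (\ref{perimeter}) homogenizes to $\int\Phi(\nu_E)\,d\mathcal H^{n-1}$, where
\begin{equation}\label{cell}
\Phi(p)=\min_{v\in BV(\mathbb T^n)}\int_{\mathbb T^n}F(x,p+Dv)
\end{equation}
is the \emph{stable norm}, or effective surface tension (see \cite{CL,CT}).

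De Giorgi's theorem says that a Euclidean minimizer which is sufficiently flat in $B_R$ is a graph with small slope in $B_{R/2}$. Our question is whether such a theorem holds for (\ref{perimeter}), above the scale of the period, with a flatness threshold independent of $R$. Equivalently, we ask for an estimate in the unit ball for the metrics $g(x/\varepsilon)$ that is uniform in $\varepsilon$.

Uniform estimates in periodic homogenization go back to Avellaneda and Lin \cite{AL}. They were extended to uniformly convex functionals in \cite{MS,AS}, and to several free boundary problems in \cite{AK,Feldman,AF}. The closest of these results to ours is Feldman's theorem \cite{Feldman} that flat free boundaries of the one-phase problem are Lipschitz at large scales. Each of these works transfers an improvement of flatness from the homogenized problem to the oscillating one.

For (\ref{perimeter}) there is no such estimate to transfer. The classical regularity theory for anisotropic perimeters needs a uniformly elliptic integrand that is smooth \cite{SSA}, or at least $C^{1,1}$ \cite{Figalli}. The stable norm is known to be strictly convex \cite{AB1,CGN}. However, it may have corners in all rational directions \cite{AB2,CGN,FM}, and it may be flat to infinite order \cite{KlS}. The existing theory has concentrated on the plane-like minimizers, those which stay within a bounded distance of a hyperplane. They were constructed in all directions by Caffarelli and de la Llave \cite{CL}, following Hedlund \cite{Hedlund}, Moser \cite{Moser} and Bangert \cite{Bangert}. We know of no earlier uniform regularity theorem for minimizers of a general periodic metric in dimension $n\ge3$.

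Given a unit vector $\nu$ and $t,h\ge0$, we say that $E$ is \emph{$(t,h)$-Lipschitz} in a ball $B$, in the direction $\nu$, if
\begin{equation}\label{def-lip}
(x-y)\cdot\nu\le t|x-y|+h\quad\text{for all } x\in E\cap B,\ y\in B\setminus E .
\end{equation}
For $t=0$ this is flatness: $\partial E\cap B$ lies in a slab of width $h$. For $t<1$ it implies that $\partial E\cap B$ lies within distance $h/(1-t)$ of a graph with Lipschitz constant $t/\sqrt{1-t^2}$. Minimizers are always represented by open sets, as explained in Section 2. We write $B_R$, $B_{R/2},\dots$ for concentric balls with an arbitrary center.

The first four theorems below are proved in Section 8.

\begin{thm}\label{main}
Let $g$ be a smooth metric satisfying (\ref{periodic}). There exist $C$ and $L$, depending only on $g$, with the following property. Let $t\ge0$, $0<\theta<1$, $\lambda=e^{-C/\theta}$ and $R\ge R_0(g,\theta)$. Let $E$ be a minimizer in $B_R$ which is $(t,\lambda R)$-Lipschitz in $B_R$ in the direction $\nu$. Then $E$ is $(t+\theta,L)$-Lipschitz in $B_{R/2}$ in the same direction. Moreover, if $k\in\Z^n$ and $k\cdot\nu\ge(t+\theta)|k|$, then
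\begin{equation}\label{birkhoff}
x\in E\ \Longrightarrow\ x-k\in E\qquad\text{whenever } x,\ x-k\in B_{R/2}.
\end{equation}
\end{thm}

Thus, if minimizers for $g(x/\varepsilon)$ converge to a Lipschitz subgraph, then in the interior their boundaries lie within $O(\varepsilon)$ of uniformly Lipschitz graphs. The next theorem has no flatness hypothesis.

\begin{thm}\label{partial}
Let $g$ and $L$ be as in Theorem \ref{main}, and let $0<\theta<1$. There exist $C_\theta$ and $r_\theta$, depending only on $g$ and $\theta$, such that the following holds. If $E$ is a minimizer in $B_R$ and $r_\theta\le r\le R/400$, then for every $x\in\partial E\cap B_{R/2}$ outside a union of at most
$$
C_\theta\,(R/r)^{n-2}
$$
balls of radius $r$, the set $E$ is $(\theta,L)$-Lipschitz in $B(x,r)$ in some direction.
\end{thm}

Letting the scale tend to infinity, we obtain a Bernstein theorem and a regularity theorem for the homogenized problem.

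\begin{thm}\label{bernstein}
Let $E$ be a minimizer in $\R^n$. Suppose that $R_j^{-1}E\to\{x\cdot\nu<0\}$ in $L^1_{loc}$ for some unit vector $\nu$ and some sequence $R_j\to\infty$. Then
$$
\{x\cdot\nu<s-L\}\subset E\subset\{x\cdot\nu<s\}
$$
for some $s\in\R$, and $E-k\subset E$ for every $k\in\Z^n$ with $k\cdot\nu>0$.
\end{thm}

\begin{thm}\label{homogenized}
Let $\Phi$ be the stable norm of a smooth periodic metric, and let $G$ be a minimizer of $\int\Phi(\nu_G)\,d\mathcal H^{n-1}$ in an open set $U$. Then $\partial G\cap U$ is locally a Lipschitz graph outside a relatively closed set $S$ of locally finite $\mathcal H^{n-2}$ measure. No point $x$ of the reduced boundary belongs to $S$. At such a point, the Lipschitz constant of $\partial G\cap B(x,r)$ over the tangent plane tends to $0$ with $r$.
\end{thm}

The Simons cone shows that the hypothesis at infinity in Theorem \ref{bernstein} cannot be removed in general. We do not claim that the exponent $n-2$ in Theorems \ref{partial} and \ref{homogenized} is optimal.

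All of these results rest on the following estimate, which is proved in Section 3. The Appendix shows that it is sharp up to the value of $C$.

\begin{thm}\label{convexity}
There exists $C=C(g)$ such that for all unit vectors $p\ne q$,
\begin{equation}\label{convexity-estimate}
\Phi(p)+\Phi(q)-\Phi(p+q)\ge\exp\Big(-\frac{C}{|p-q|}\Big).
\end{equation}
\end{thm}

The proofs never differentiate $\Phi$. Suppose that $E$ is $(t,\lambda R)$-Lipschitz. We rearrange a mollification of $E$ along lines transversal to its boundary. By (\ref{convexity-estimate}), each piece of boundary that faces the wrong way by an angle $\beta$ yields a gain of $e^{-C/\beta}$ times its area. The cost of localizing the rearrangement is only about $\lambda$ times the area that faces the wrong way. So we may take $\beta\approx1/|\log\lambda|$, and we find that $\lambda$ improves to $\lambda^2$ while $t$ increases by $C/|\log\lambda|$. These increments are summable along a suitable sequence of scales. The last step, to the scale of the period, compares $E$ with its lattice translates, and so does the proof of Theorem \ref{partial}.

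Several of these ideas have earlier sources. Improving $\varepsilon$-monotonicity at the price of a smaller cone is the scheme of Caffarelli \cite{Caffarelli} for free boundaries, where it is carried out with barriers. The rearrangement along lines is due to Miranda (see \cite[Chapter 14]{Giusti}). Combining an algebraic rate of homogenization with an iteration over scales follows \cite{AS}. Comparison with lattice translates is basic in \cite{Moser,Bangert,CL}. Kenig and Shen \cite{KS} used a lattice translation in place of an infinitesimal one to obtain Rellich estimates for periodic operators, and Lemmas \ref{translate-energy} and \ref{excess-sum} are energy inequalities of the same kind. Quantitative comparisons with translates also appear in \cite{CSV}. Finally, the proof of Theorem \ref{convexity} quantifies the crossing argument of \cite{AB1,CGN}.

\section{Notation and preliminaries}

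We use two integrands: the Riemannian integrand in (\ref{perimeter}) and, for Theorem \ref{homogenized}, the integrand $F(x,p)=\Phi(p)$. Each is continuous, periodic in $x$, and a norm in $p$, with
$$
\Lambda^{-1}|p|\le F(x,p)\le\Lambda|p| .
$$
By Jensen's inequality, (\ref{cell}) gives the same norm $\Phi$ for both. Sections 3 and 6 and the last part of this section concern the Riemannian integrand only. The rest of this section and Sections 4, 5 and 7 apply to both. Unless otherwise indicated, $C$ and $c$ denote positive constants depending only on $g$.

For $u\in BV_{loc}$ we write $F(x,Du)$ for the measure $F(x,Du/|Du|)|Du|$. Thus $\mu_E=F(x,D\chi_E)$.

\medskip

\noindent{\bf Density estimates.}

The facts in this part are standard; see \cite{CL,Maggi}. After a change on a null set, a minimizer $E$ in $U$ is open and $\partial E\cap U=\spt\mu_E$. For $B=B(x,r)\subset U$ one has
\begin{equation}\label{density}
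\mu_E(B)\le Cr^{n-1},\qquad
|B\cap E|\ge cr^n\ \text{ if } x\in\overline E,\qquad
|B\setminus E|\ge cr^n\ \text{ if } x\notin E .
\end{equation}
Hence $\mu_E(B)\ge cr^{n-1}$ if $x\in\partial E$. For a minimizer in $B_R$, a covering argument then gives
\begin{equation}\label{minkowski}
\big|\{x\in B_{7R/8}:\ \dist(x,\partial E)\le\ell\}\big|\le C\ell R^{n-1}
\quad\text{for } 0<\ell\le R/16 .
\end{equation}

Any sequence of minimizers $E_j$ has a subsequence converging in $L^1_{loc}$ to a minimizer $E$. By (\ref{density}), limits of points of $\overline{E_j}$ lie in $\overline E$, and limits of points outside $E_j$ lie outside $E$. The limit is still a minimizer if the $E_j$ only minimize up to additive errors that tend to zero.

\medskip

\noindent{\bf Comparison inequalities.}

For sets of locally finite perimeter one has
\begin{equation}\label{submodular}
\mu_{G\cap H}+\mu_{G\cup H}\le\mu_G+\mu_H .
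\end{equation}
Let $Y$ be a $C^1$ vector field with $Y(x)\cdot p\le F(x,p)$ for all $x$ and $p$. The measure $\sigma^Y_G=\mu_G+Y\cdot D\chi_G$ is nonnegative, and (\ref{submodular}) gives
\begin{equation}\label{defect-sub}
\sigma^Y_{G\cap H}\le\sigma^Y_G+\sigma^Y_H .
\end{equation}
If $G'\subset G$ and $G\setminus G'\Subset V$, the divergence theorem gives
\begin{equation}\label{defect-div}
\mu_G(V)-\mu_{G'}(V)=\sigma^Y_G(V)-\sigma^Y_{G'}(V)+\int_{G\setminus G'}\dv Y\,dx .
\end{equation}

By a \emph{cut-off} we mean a compactly supported Lipschitz function with values in $[0,1]$.

\begin{lemma}\label{basic}
Let $E$ be a minimizer in $U$, let $u\in BV_{loc}(U)$, and let $\eta$ be a cut-off supported in $U$. Then
$$
\int\eta\,d\mu_E\le\int\eta\,F(x,Du)+\Lambda\int|\nabla\eta|\,|u-\chi_E|\,dx .
$$
\end{lemma}

\begin{proof}
Let $v=\eta u+(1-\eta)\chi_E$, and let $V$ be open with $\spt\eta\subset V\Subset U$. For $0<s<1$ the set $\{v>s\}$ is a competitor for $E$. By the coarea formula, $\mu_E(V)\le\int_VF(x,Dv)$. Now use $Dv=\eta Du+(1-\eta)D\chi_E+(u-\chi_E)\nabla\eta$ and the triangle inequality.
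\end{proof}

\noindent{\bf The cell problem.}

Let $\mathcal Z$ be the set of smooth, periodic, divergence-free fields $z$ with $z(x)\cdot p\le F(x,p)$ for all $x$ and $p$. Let $\bar z$ denote the mean of $z$. We use two results from \cite{CT,CGN}.

\begin{itemize}
\item[(C1)] There exists $M=M(g)$ such that for every $p$, problem (\ref{cell}) has a solution $v_p$ with $|v_p|\le M|p|$. For a.e.\ $s$, the set $\{p\cdot x+v_p(x)<s\}$ is a minimizer in $\R^n$.
\item[(C2)] $\Phi(p)=\sup\{\bar z\cdot p:\ z\in\mathcal Z\}$.
\end{itemize}

In the references (C2) is stated with bounded measurable fields. Since $F$ is continuous, one obtains smooth fields by mollifying and multiplying by a factor close to $1$. For $F=\Phi$, both statements hold with $v_p=0$ and constant $z$.

\medskip

\noindent{\bf Lipschitz sets and graphs.}

Take coordinates $x=(x',x_n)$ with $x_n=x\cdot\nu$. Let $t<1$ and $\tau=t/\sqrt{1-t^2}$. If $d\ge\tau b\ge0$ and $b\ge 0$, then $t\sqrt{d^2+b^2}\le\tau b+t(d-\tau b)$. So (\ref{def-lip}) implies $x_n-y_n\le\tau|x'-y'|+h/(1-t)$. If $E\cap B$ and $B\setminus E$ are nonempty, the $\tau$-Lipschitz function $\psi(y')=\sup_{x\in E\cap B}(x_n-\tau|x'-y'|)$ therefore satisfies
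\begin{equation}\label{graph}
B\cap\Big\{x_n<\psi(x')-\frac h{1-t}\Big\}\subset B\cap E\subset\{x_n\le\psi(x')\}.
\end{equation}
Here $B=\R^n$ is allowed.

\medskip

\noindent{\bf Riemannian minimizers.}

For the integrand in (\ref{perimeter}) we use three classical theorems.

\begin{itemize}
\item[(R1)] The boundary of a minimizer $E$ is a smooth minimal hypersurface, with $E$ on one side, outside a closed singular set of dimension at most $n-8$. If minimizers $E_j$ converge to $E$ in $L^1_{loc}$, then near each regular point of $\partial E$ the boundaries $\partial E_j$ are single graphs that converge smoothly \cite{SimonBook}.
\item[(R2)] If $E$ is a minimizer in $\R^n$ and $\partial E$ is connected, then the regular part of $\partial E$ is connected \cite[Theorem A]{Ilmanen}.
\item[(R3)] If $E_1\subset E_2$ are minimizers in $\R^n$ with connected boundaries, then either $E_1=E_2$ or $\partial E_1\cap\partial E_2=\emptyset$ \cite{Simon}.
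\end{itemize}

The connectedness needed in (R2) and (R3) comes from the next lemma.

\begin{lemma}\label{connected}
Let $E$ be a minimizer in $\R^n$. Suppose that, in some orthonormal coordinates,
$$
\{x_n<\psi(x')-H\}\subset E\subset\{x_n<\psi(x')+H\}
$$
with $\psi$ Lipschitz and $H<\infty$. Then $\partial E$ is connected.
\end{lemma}

\begin{proof}
Suppose that $V$ is a component of $E$ other than the one containing $\{x_n<\psi-H\}$. Then $|x_n-\psi|\le H$ on $V$. By (R1), $V$ has locally finite perimeter and $\mu_E=\mu_V+\mu_{E\setminus V}$. Lemma \ref{basic} with $u=\chi_{E\setminus V}$ gives $\int\eta\,d\mu_V\le\Lambda\int_V|\nabla\eta|$ for every cut-off $\eta$. Integrating $\partial_n\big((x_n-\psi)\eta\big)$ over $V$, we get
$$
\int_V\eta\le H\Lambda\int\eta\,d\mu_V+H\int_V|\nabla\eta|\le H(\Lambda^2+1)\int_V|\nabla\eta| .
$$
Take $\eta=(e^{-\alpha|x|}-\delta)_+$ with $\alpha H(\Lambda^2+1)<1$, and let $\delta\to0$. This gives $|V|=0$, a contradiction.

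So $E$ is connected, and so is $\R^n\setminus\overline E$ by the same argument. Their closures are closed connected sets that cover $\R^n$. Since $\R^n$ is unicoherent, their intersection $\partial E$ is connected.
\end{proof}

\section{Strict convexity of the stable norm}

This section contains the proof of Theorem \ref{convexity}. Two plane-like minimizers whose normals differ by $\theta$ cross within a distance $C/\theta$. We show that their intersection then fails to be minimizing by at least $e^{-C/\theta}$.

Let $\mathcal P$ be the class of minimizers $E$ in $\R^n$ such that
$$
\{x\cdot p<s-M\}\subset E\subset\{x\cdot p<s+M\}
$$
for some unit vector $p$ and some $s\in\R$. Let $Q_r=\{|y'|<r,\ |y_n|<r\}$. We call $x\in\partial E$ \emph{$r$-regular} if, in some orthonormal coordinates centered at $x$,
\begin{equation}\label{r-regular}
E\cap Q_r=Q_r\cap\{y_n<f(y')\},\qquad f(0)=0,\quad\nabla f(0)=0,\quad|\nabla^2f|\le\frac1{10r},
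\end{equation}
with $f$ smooth. Such a point is also $r'$-regular for every $r'<r$.

\begin{lemma}\label{chain}
There exists $r=r(g)\in(0,1]$ with the following property. For $E\in\mathcal P$ and $a,b\in\partial E$, there are $r$-regular points $x_0,\dots,x_N$ with
$$
|x_0-a|\le1,\qquad|x_N-b|\le1,\qquad|x_{i+1}-x_i|\le r/10,\qquad N\le C(1+|a-b|).
$$
\end{lemma}

\begin{proof}
The class $\mathcal P$ is invariant under lattice translations. Those of its members whose boundary meets $[0,1]^n$ form a compact family. Regular points are dense in the boundary of any limit. So by compactness and (R1), there is $r_1\in(0,1]$ such that $B(a,1)$ contains an $r_1$-regular point whenever $E\in\mathcal P$ and $a\in\partial E$.

We claim that for some integer $j\ge 1/r_1$, any two $r_1$-regular points of any $E\in\mathcal P$ at distance at most $4M+3$ are joined by a chain of at most $j^2$ points that are $(1/j)$-regular, with steps at most $1/(10j)$. If not, take counterexamples $(E_j,a_j,b_j)$. After lattice translations and passage to a subsequence, they converge to some $(E,a,b)$ with $E\in\mathcal P$. Near $a$ and $b$ the boundary $\partial E$ is a $C^{1,1}$ graph, so both points are regular. By Lemma \ref{connected} and (R2), they are joined by a smooth path in the regular part of $\partial E$. By (R1), for large $j$ the points $a_j$ and $b_j$ are joined in $\partial E_j$ by a path of bounded length whose points are $r_2$-regular, with $r_2>0$ independent of $j$. Subdividing this path gives an admissible chain of $O(j)$ points, a contradiction.

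Let $r=1/j$, and let $a,b\in\partial E$ be arbitrary. Every point of the segment $[a,b]$ is within distance $2M$ of $\partial E$. Divide the segment into pieces of length at most $1$. Choose an $r_1$-regular point within $2M+1$ of each division point, and within $1$ of each endpoint. Then apply the claim to consecutive points.
\end{proof}

We fix this value of $r$. For $G\subset E$ and $x\in\partial E$, let
$$
A(x,t)=\big|\{y\in G\cap B(x,r/10):\ \dist(y,\partial E)<t\}\big| .
$$
The following form of the Hopf lemma requires no regularity of $G$.

\begin{lemma}\label{barrier}
There exist $\kappa\in(0,1)$ and $t_0\in(0,r/40]$, depending only on $g$, with the following property. Let $E\in\mathcal P$, let $G\subset E$ have locally finite perimeter, and let $z\in\mathcal Z$. If $x$ is $r$-regular, $\tilde x\in\partial E$, $|\tilde x-x|\le r/10$ and $0<t\le t_0$, then
$$
A(\tilde x,\kappa t)\le CA(x,t)+\frac Ct\,\sigma_G^z(B(x,2)).
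$$
\end{lemma}

\begin{proof}
We use the coordinates in (\ref{r-regular}). For a large $\alpha$ to be chosen, let
$$
\phi(y')=e^{-\alpha|y'|^2}-e^{-\alpha r^2/4},\qquad
\psi(y)=y_n-f(y')+t\phi(y'),\qquad Y=F_p(y,\nabla\psi).
$$
Once $\alpha$ is fixed, we take $t_0\le r/40$ so that $t_0|\nabla\phi|\le1$. The set
$$
W=\{y\in Q_r:\ f-t\phi<y_n<f\}
$$
is compactly contained in $Q_r$, and $|y'|<r/2$ on $W$.

Let $H=\{\psi<0\}$ and $G'=G\setminus W$. Since $G\subset E$, we have $G'=G\cap H$ a.e.\ in $Q_r$. Also $Y\cdot p\le F(y,p)$ for all $p$, with equality for $p=\nabla\psi$. Hence $\sigma_H^Y=0$, and (\ref{defect-sub}) gives $\sigma^Y_{G'}\le\sigma^Y_G$ in $Q_r$. Using (\ref{defect-div}) first for $Y$ and then for $z$, we obtain
\begin{equation}\label{barrier-1}
\int_{G\cap W}\dv Y\le\mu_G(Q_r)-\mu_{G'}(Q_r)\le\sigma^z_G(Q_r).
\end{equation}

Write $a_{ij}=F_{p_ip_j}(y,\nabla\psi)$. Then
$$
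\dv Y=\Big[\sum_{i\le n}F_{p_iy_i}(y,\nabla\psi)-\sum_{i,j<n}a_{ij}f_{ij}\Big]+t\sum_{i,j<n}a_{ij}\phi_{ij}.
$$
By the minimal surface equation, the bracket vanishes if $(y,\nabla\psi)$ is replaced by $((y',f),(-\nabla f,1))$. On $W$ it is therefore bounded in absolute value by $Ct(\phi+|\nabla\phi|)$. The kernel of $F_{pp}(y,p)$ is $\R p$, and $\nabla\psi=(p',1)$ with $|p'|\le2$. So $(a_{ij})_{i,j<n}$ is bounded and uniformly positive definite. It follows that
$$
\dv Y\ge t\,e^{-\alpha|y'|^2}\big(c\alpha^2|y'|^2-C\alpha-C\big)\quad\text{on } W,
$$
with $c$ and $C$ independent of $\alpha$. Fix $\alpha$ so large that the last factor is at least $1$ for $|y'|\ge r/20$. Then (\ref{barrier-1}) yields
$$
|G\cap W|\le C\,\big|G\cap W\cap\{|y'|<r/20\}\big|+\frac Ct\,\sigma^z_G(Q_r).
$$

The set on the right is contained in the set defining $A(x,t)$. For the left side, let $2\kappa$ be the value of $\phi$ at $|y'|=r/5$. Suppose that $y\in E\cap B(\tilde x,r/10)$ and $\dist(y,\partial E)<\kappa t$. Then $|y|<r/5$ and $0<f(y')-y_n<2\kappa t\le t\phi(y')$, so $y\in W$. Thus $A(\tilde x,\kappa t)\le|G\cap W|$.
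\end{proof}

\noindent{\bf Proof of Theorem \ref{convexity}.}
Let $\theta=|p-q|$, and let $\Delta\ge0$ be the left side of (\ref{convexity-estimate}). If $|p+q|\le\Lambda^{-2}$, then $\Delta\ge\Lambda^{-1}$ and we are done. Otherwise there is a unit vector $e\perp p$ with
$$
e\cdot q=\tfrac12|p-q||p+q|\ge c\theta .
$$

Let $\epsilon>0$. By (C2), choose $z\in\mathcal Z$ with $\bar z\cdot(p+q)\ge\Phi(p+q)-\epsilon$. Put $u_p=p\cdot x+v_p$. The periodic measure $F(x,Du_p)-z\cdot Du_p$ is nonnegative and has mass $\Phi(p)-\bar z\cdot p\le\Delta+\epsilon$ per cell. By the coarea formula it equals $\int\sigma^z_{\{u_p<s\}}\,ds$. The same holds for $q$.

Let $\rho=K/\theta$, where $K=K(g)$ is large. By (C1), we can choose $s,s'\in(0,1)$ so that $E=\{u_p<s\}$ and $E'=\{u_q<s'\}$ belong to $\mathcal P$ and
$$
(\sigma^z_E+\sigma^z_{E'})(B(0,\rho))\le\delta:=C\rho^n(\Delta+\epsilon).
$$
Let $G=E\cap E'$. By (\ref{defect-sub}), $\sigma_G^z(B(0,\rho))\le\delta$.

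For any $T>0$ there are points $a,b\in\partial E$ within distance $M+1$ of $Te$ and $-Te$, respectively. With $T=C/\theta$ we get $a\cdot q\ge M+3$ and $b\cdot q\le-M-3$. Hence $G\cap B(a,2)=\emptyset$, while $G=E$ in $B(b,2)$. Let $x_0,\dots,x_N$ be the chain given by Lemma \ref{chain}, so that $N\le C/\theta$. These constants do not depend on $K$. So all the balls $B(x_i,2)$ lie in $B(0,\rho)$ if $K$ is large.

Let $t_i=\kappa^it_0$ and $A_i=A(x_i,t_i)$. Then $A_0=0$, and Lemma \ref{barrier} gives $A_{i+1}\le CA_i+C\kappa^{-i}\delta$. Hence $A_N\le C^N\delta$. On the other hand, (\ref{density}) gives $A_N\ge|E\cap B(x_N,t_N)|\ge c\kappa^{nN}$. Therefore $\delta\ge e^{-C/\theta}$. Letting $\epsilon\to0$ and absorbing $C\rho^n$ into the exponential, we obtain (\ref{convexity-estimate}).
\qed

\medskip

We will use the theorem in the following form. Let $q\ne0$, and let $\zeta$ be a subgradient of $\Phi$ at $q$. Thus $\zeta\cdot q=\Phi(q)$, and $\zeta\cdot p\le\Phi(p)$ for all $p$. Since $\Phi(p+q)\ge\zeta\cdot p+\Phi(q)$, homogeneity gives
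\begin{equation}\label{gain}
\Phi(p)-\zeta\cdot p\ge e^{-C/\theta}|p|\qquad\text{if } p\neq0\ \text{ and }\ \Big|\frac p{|p|}-\frac q{|q|}\Big|\ge\theta>0 .
\end{equation}

\section{Energy estimates for mollified minimizers}

We show here that a mollified minimizer almost minimizes the homogenized energy, with an algebraic error. Fix an even $\varphi\in C^\infty(\R^n)$ with integral $1$, positive in $B(0,1)$ and zero elsewhere. Let
$$
\varphi_\ell(x)=\ell^{-n}\varphi(x/\ell),\qquad w=\varphi_\ell*\chi_E .
$$
We always assume that $\ell\ge\ell_0$, where $\ell_0=\ell_0(n)$ is large.

\begin{lemma}\label{lower}
If $E$ is a minimizer in $B(x,3\ell)$, then $\Phi(\nabla w(x))\le(\varphi_\ell*\mu_E)(x)+C\ell^{-2}$.
\end{lemma}

\begin{proof}
Let $\psi=\varphi_\ell(x-\cdot)$ and $z\in\mathcal Z$. Then
$$
\int_Ez\cdot\nabla\psi=-\int\psi\,z\cdot D\chi_E\le(\varphi_\ell*\mu_E)(x),\qquad
\int_E\bar z\cdot\nabla\psi=-\bar z\cdot\nabla w(x).
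$$
We estimate $\int_E(z-\bar z)\cdot\nabla\psi$ on each closed unit lattice cube that meets $B(x,\ell)$. Note that $|z|\le\Lambda$. A cube contained in $E$ contributes $O(\ell^{-n-2})$, because $z-\bar z$ has mean zero on it. There are $O(\ell^n)$ such cubes. A cube meeting $\partial E$ contributes $O(\ell^{-n-1})$, and by (\ref{minkowski}) there are $O(\ell^{n-1})$ of those. The total is $O(\ell^{-2})$, uniformly in $z$. Since $\Phi$ is even, the lemma follows from (C2).
\end{proof}

\begin{lemma}\label{upper}
Let $\eta$ be a cut-off with $|\nabla\eta|\le1/\ell$. Let $Z$ be an open set containing the $2\ell$-neighborhood of $\spt\eta$. Let $v\in BV(Z)$ and $V=\varphi_\ell*v$. Then there exists $u\in BV(\R^n)$ such that
$$
\int\eta\,F(x,Du)+\Lambda\int|\nabla\eta||u-V|\le\int\eta\,\Phi(\nabla V)+C\ell^{-1/2}|Dv|(Z).
$$
\end{lemma}

\begin{proof}
Let $s=\ell^{1/2}$. Take a smooth partition of unity $\{\omega_j\}$ with $\spt\omega_j\subset B(x_j,s)$ and $|\nabla\omega_j|\le C/s$, where the $x_j$ form a cubic grid with mesh comparable to $s$. Keep only the indices for which $\spt\omega_j$ meets $\spt\eta$. Put
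$$
p_j=\nabla V(x_j),\qquad m_j=\ell^{-n}|Dv|(B(x_j,\ell+s)).
$$
Then $|p_j|\le Cm_j$ and $\sum_js^nm_j\le C|Dv|(Z)$. On $B(x_j,s)$ we have $|\nabla^2V|\le Cm_j/\ell$, and so $|\nabla V-p_j|\le Cm_j/s$.

Define $u=V+\sum_j\omega_jv_{p_j}$ near $\spt\eta$, and cut it off farther away. Near $\spt\eta$,
$$
Du=\sum_j\omega_j(p_j+Dv_{p_j})+\sum_j\big(\omega_j(\nabla V-p_j)+v_{p_j}\nabla\omega_j\big).
$$
By (C1), the $j$th term of the second sum has $L^1$ norm at most $Cs^{n-1}m_j$. So does $|\nabla\eta|\,\omega_jv_{p_j}$. The periodic measure $F(x,p_j+Dv_{p_j})$ has mass $\Phi(p_j)$ per cell, and $\eta\omega_j$ oscillates by at most $C/s$ on each cell. Hence
$$
\int\eta\omega_jF(x,p_j+Dv_{p_j})\le\Phi(p_j)\int\eta\omega_j+Cs^{n-1}m_j\le\int\eta\omega_j\Phi(\nabla V)+Cs^{n-1}m_j .
$$
Summing over $j$ finishes the proof.
\end{proof}

\begin{thm}\label{almost}
Let $E$ be a minimizer in $B_R$, and let $\ell\le\rho\le R/100$. Let $\eta$ be a cut-off with $|\nabla\eta|\le1/\rho$, and let $Z\subset B_{3R/4}$ be an open set containing the $2\ell$-neighborhood of $\spt\eta$. Then for every $v\in BV(Z)$,
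$$
\int\eta\,\Phi(\nabla w)\le\int\eta\,\Phi(Dv)+\frac\Lambda\rho\int_Z|v-w|
+C\Big(\frac\ell\rho+\ell^{-1/2}\Big)\big(R^{n-1}+|Dv|(Z)\big).
$$
\end{thm}

\begin{proof}
Both $\nabla w$ and $w-\chi_E$ vanish outside the $\ell$-neighborhood of $\partial E$. Also $|\varphi_\ell*\eta-\eta|\le\ell/\rho$. So Lemma \ref{lower} and (\ref{minkowski}) give
$$
\int\eta\,\Phi(\nabla w)\le\int\eta\,d\mu_E+C\Big(\frac\ell\rho+\frac1\ell\Big)R^{n-1}.
$$
By Lemmas \ref{basic} and \ref{upper},
$$
\int\eta\,d\mu_E\le\int\eta\,\Phi(\nabla V)+\frac\Lambda\rho\int_{\spt\eta}|V-\chi_E|+C\ell^{-1/2}|Dv|(Z).
$$
By Jensen's inequality,
$$
\int\eta\,\Phi(\nabla V)\le\int(\varphi_\ell*\eta)\,\Phi(Dv)\le\int\eta\,\Phi(Dv)+\frac{C\ell}\rho|Dv|(Z).
$$
It remains to note that $\int_{\spt\eta}|V-v|\le\ell\,|Dv|(Z)$ and $\int_Z|w-\chi_E|\le C\ell R^{n-1}$.
\end{proof}

\section{Large-scale Lipschitz estimates}

The direction $\nu$ is fixed in this section, and $m=2n+1$. The central step is the following.

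\begin{thm}\label{improvement}
There exist $\lambda_0\in(0,1/4)$ and $C_0$, depending only on $g$, with the following property. Let $t\ge0$, $0<\lambda\le\lambda_0$ and $R\ge\lambda^{-3m}$. If a minimizer $E$ in $B_R$ is $(t,\lambda R)$-Lipschitz in $B_R$, then it is $\big(t+C_0|\log\lambda|^{-1},\,\lambda^2R\big)$-Lipschitz in $B_{R/2}$.
\end{thm}

We may assume that $t<1$, since otherwise there is nothing to prove. Let $K\ge1$ be a constant to be chosen, and put
$$
h=\lambda R,\qquad\ell=\lambda^mR,\qquad\beta=\frac K{|\log\lambda|},\qquad d=\frac R{16m},\qquad\rho=\frac{\beta d}{200},\qquad T=\frac{10\rho}\beta=\frac d{20}.
$$
Then $\ell^{-1/2}\le\lambda^m$. We choose $\lambda_0$ after $K$, so small that $\beta\le1/2$ and $\ell_0\le\ell\le h\le\rho/5$. Let $w=\varphi_\ell*\chi_E$ and $\Gamma_s=\{e\in S^{n-1}:\ e\cdot\nu\ge s\}$. The failure of $w$ to decrease in the directions of $\Gamma_s$ is measured by
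$$
a(s,r)=\sup_{e\in\Gamma_s}\ R^{1-n}\int_{B_r}(\partial_ew)_+\,dx ,
$$
which we take to be $0$ if $\Gamma_s$ is empty.

\begin{lemma}\label{caccioppoli}
There exists $C_1\ge1$, depending only on $g$ and not on $K$, such that for $s\ge t+\beta$ and $0<r\le 3R/4-d$,
$$
a(s+\beta,r)\le e^{C_1/\beta}\big(\lambda\,a(s,r+d)+\lambda^m\big).
$$
\end{lemma}

\begin{proof}
Let $x,\tilde x\in B_{3R/4}$ with $w(x)>0$ and $w(\tilde x)<1$. Then $x$ is within $\ell$ of $E$, and $\tilde x$ is within $\ell$ of its complement. Hence
\begin{equation}\label{w-lip}
(x-\tilde x)\cdot\nu\le t|x-\tilde x|+5h .
\end{equation}

Fix $e\in\Gamma_s$ and $x_0\in\partial E\cap B_{r+\ell}$. Write $x=x_0+y+\tau e$ with $y\perp e$, and let
$$
Z=\{|y|<4\rho,\ |\tau|<3T\}\subset B_{r+d}.
$$
Note that $0<w(x_0)<1$. If $x\in Z$, $\tau>0$ and $w(x)>0$, then (\ref{w-lip}) with $\tilde x=x_0$ gives $\beta\tau\le2|y|+5h<10\rho$. So in $Z$ we have $w=0$ for $\tau\ge T$. In the same way, $w=1$ for $\tau\le-T$. Next apply (\ref{w-lip}) to two points with the same $y$. It shows that on each line there is an interval $I_y\subset[-T,T]$, of length at most $5h/\beta$, with $w=1$ before $I_y$ and $w=0$ after it.

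We rearrange $w$ along these lines. Let
$$
f(y)=-T+\int_{-T}^Tw\,d\tau\in I_y,\qquad v=\chi_{\{\tau<f(y)\}},\qquad
q(y)=\int_{-T}^T\nabla w\,d\tau=\nabla f(y)-e .
$$
Then $Dv$ is the image of $q(y)\,dy$ on the graph of $f$. In particular,
$$
|Dv|(Z)\le\int_Z|\nabla w|\le CR^{n-1}.
$$

To estimate $v-w$, let $b(y)=\int_{-T}^T(\partial_ew)_+\,d\tau$. If $b(y)\ge1/4$, then $\int|v-w|\,d\tau\le|I_y|\le20hb(y)/\beta$. If $b(y)<1/4$, pick $\tau_0$ at which $w=1/2$. Then $w\le3/4$ for $\tau>\tau_0$ and $w\ge1/4$ for $\tau<\tau_0$. So
$$
|w-\chi_{\{\tau<\tau_0\}}|\le3\min(w,1-w)\le3|w-\chi_E| .
$$
Since $|f(y)-\tau_0|\le\int|w-\chi_{\{\tau<\tau_0\}}|\,d\tau$, in this case $\int|v-w|\,d\tau\le6\int|w-\chi_E|\,d\tau$. Integrating in $y$ and using (\ref{minkowski}), we obtain
\begin{equation}\label{cost}
\int_Z|v-w|\le\frac{20h}\beta\,R^{n-1}a(s,r+d)+C\ell R^{n-1}.
\end{equation}

We now estimate the gain in energy. Let
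$$
\eta_1(y)=\min\{1,(3-|y|/\rho)_+\},\qquad\eta=\min\{\eta_1(y),(2-|\tau|/T)_+\}.
$$
Then $\eta$ and $Z$ are admissible in Theorem \ref{almost}, and $\eta=\eta_1(y)$ for $|\tau|\le T$. If $\zeta(y)$ is a subgradient of $\Phi$ at $q(y)$, then
$$
\int\eta\,\Phi(\nabla w)-\int\eta\,\Phi(Dv)=\int\eta_1(y)\int_{-T}^T\big(\Phi(\nabla w)-\zeta(y)\cdot\nabla w\big)\,d\tau\,dy ,
$$
and the integrand is nonnegative. Let $\gamma=\beta/(4\sqrt n)$ and $S_e=\{\partial_ew>\gamma|\nabla w|\}$. Since $q\cdot e=-1$, the unit vectors $\nabla w/|\nabla w|$ and $q/|q|$ differ by at least $\gamma$ on $S_e$. By (\ref{gain}), the right side is at least $e^{-C/\beta}\int_{S_e\cap B(x_0,2\rho)}|\nabla w|$.

Combine this with Theorem \ref{almost} and (\ref{cost}). We have $R/\rho\le C/\beta$, and powers of $1/\beta$ can be absorbed into $e^{C/\beta}$. Thus
$$
R^{1-n}\int_{S_e\cap B(x_0,2\rho)}|\nabla w|\le e^{C/\beta}\big(\lambda\,a(s,r+d)+\lambda^m\big).
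$$
Let $x_0$ run over a maximal $\rho$-separated subset of $\partial E\cap B_{r+\ell}$. It has at most $C\beta^{-n}$ points, and the balls $B(x_0,2\rho)$ cover $B_r\cap\{\nabla w\ne0\}$. Hence, for every $e\in\Gamma_s$,
\begin{equation}\label{wrong-way}
R^{1-n}\int_{S_e\cap B_r}|\nabla w|\le e^{C/\beta}\big(\lambda\,a(s,r+d)+\lambda^m\big).
\end{equation}

Finally, let $e'\in\Gamma_{s+\beta}$, and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis. Normalize the $2n$ vectors $e'\pm\frac\beta2\mathbf e_i$. The resulting unit vectors $e$ are within $\beta$ of $e'$, so they belong to $\Gamma_s$. At each point, $\pm\partial_iw\ge|\nabla w|/\sqrt n$ for some index and sign. So the $2n$ sets $S_e$ cover $\{\partial_{e'}w>0\}$, and the lemma follows from (\ref{wrong-way}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{improvement}.}
Take $K=2C_1$, so that $e^{C_1/\beta}=\lambda^{-1/2}$. For $0\le j\le2m$, let $a_j=a(t+(j+1)\beta,\,3R/4-jd)$. Then $a_0\le C$ by (\ref{density}). Lemma \ref{caccioppoli} gives $a_{j+1}\le\lambda^{1/2}a_j+\lambda^{m-1/2}$. With $t_*=t+(2m+1)\beta$, we conclude that
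\begin{equation}\label{small-a}
a(t_*,5R/8)=a_{2m}\le C\lambda^{m-1/2}.
\end{equation}

We claim that $E$ is $(t_*,\lambda^2R)$-Lipschitz in $B_{R/2}$. Suppose that $x\in E\cap B_{R/2}$ and $y\in B_{R/2}\setminus E$ violate this. Then $t_*<1$. Put $r=\lambda^2R/4$. For $x'\in B(x,r)$ and $y'\in B(y,r)$, the direction of $\xi=x'-y'$ lies in $\Gamma_{t_*}$, and the segment $[y',x']$ lies in $B_{5R/8}$. Moreover,
$$
\chi_E(x')\big(1-\chi_E(y')\big)\le\big(w(y'+\xi)-w(y')\big)_++|w-\chi_E|(x')+|w-\chi_E|(y').
$$
For fixed $\xi$, the integral in $y'$ of the first term on the right is at most $|\xi|R^{n-1}a(t_*,5R/8)$. The vector $\xi$ ranges over a ball of radius $2r$, and $|\xi|\le2R$. Integrating in $x'$ and $y'$, and using (\ref{density}), (\ref{minkowski}) and (\ref{small-a}), we get
$$
cr^{2n}\le Cr^nR^n\lambda^{m-1/2}.
$$
This says that $\lambda^{2n}\le C\lambda^{2n+1/2}$, which is false if $\lambda_0$ is small.
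\qed

\medskip

We now iterate. The ratio between the error and the radius first decreases, and then increases again as the scale of the period is approached.

\begin{thm}\label{large-scale}
There exists $C_2=C_2(g)$ with the following property. Let $t\ge0$, $R>0$ and $0<\lambda\le\lambda_0/4$. If a minimizer $E$ in $B_R$ is $(t,\lambda R)$-Lipschitz in $B_R$, then it is $\big(t+C_2|\log\lambda|^{-1},\,\lambda^{-3m}\big)$-Lipschitz in $B_{3R/4}$.
\end{thm}

\begin{proof}
Let $N=3m$. Starting from $h_0=\lambda R$, $\epsilon_0=4\lambda$ and $t_0=t$, define
$$
h_{i+1}=\epsilon_ih_i,\qquad\epsilon_{i+1}=\max\big\{\epsilon_i^{3/2},\,h_{i+1}^{-1/N}\big\},\qquad
t_{i+1}=t_i+\frac{C_0}{|\log\epsilon_i|},\qquad R_i=\frac{h_i}{\epsilon_i}.
$$
Stop at the first index $I\ge 0$ with $h_I<\lambda^{-N}$. For $i<I$ we have $h_i^{-1/N}\le\epsilon_i\le4\lambda$. Hence $I$ is finite, and for $i<I$,
$$
R_i\ge\epsilon_i^{-N},\qquad R_{i+1}\le\epsilon_i^{1/2}R_i\le R_i/2 .
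$$

Fix $x\in E\cap B_{3R/4}$. Since $R_0=R/4$, the set $E$ is $(t_0,h_0)$-Lipschitz in $B(x,R_0)$. By Theorem \ref{improvement} and induction, $E$ is $(t_i,h_i)$-Lipschitz in $B(x,R_{i-1}/2)$ for $1\le i\le I$.

As long as the maximum is given by its first entry, $|\log\epsilon_i|$ is multiplied by $3/2$ at each step. Once $\epsilon_i=h_i^{-1/N}$, we have $\epsilon_{i+1}=h_{i+1}^{-1/N}=\epsilon_i^{1-1/N}$, and this persists. So the numbers $|\log\epsilon_i|$, $i<I$, form at most two geometric progressions, and all of them are at least $|\log4\lambda|$. Therefore
$$
t_I\le t+\frac{C_0(3+N)}{|\log4\lambda|}.
$$

Let $y\in B_{3R/4}\setminus E$. Let $i\le I$ be the largest index such that $i=0$ or $|x-y|<R_{i-1}/2$. Then $(x-y)\cdot\nu\le t_I|x-y|+h_i$. If $i=I$, then $h_i<\lambda^{-N}$. If $i<I$, then $|x-y|\ge R_i/2$, and so $h_i\le8\lambda|x-y|$. The theorem follows in both cases.
\end{proof}

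\section{Monotonicity under lattice translations}

The additive constant in Theorem \ref{large-scale} blows up as $\lambda\to0$. We remove this defect by showing that the minimizer is exactly ordered with its translates.

\begin{thm}\label{monotone}
Let $t\ge0$ and $h,\theta>0$. Let $E$ be a minimizer in $B_R$ which is $(t,h)$-Lipschitz in $B_{3R/4}$ in the direction $\nu$. Suppose that $R\ge R_1(g,h,\theta)$. If $k\in\Z^n$, $k\cdot\nu\ge(t+\theta)|k|$, $x\in E$ and $x,\,x-k\in B_{5R/8}$, then $x-k\in E$.
\end{thm}

For a set $G$ and a ball $B$, let
$$
\df(G,B)=\mu_G(B)-\inf\{\mu_{G'}(B):\ G\triangle G'\Subset B\}.
$$

\begin{lemma}\label{translate-energy}
Let $E$ and $E'$ be minimizers in $U$. Let $\eta$ be a cut-off supported in $U$ that equals $1$ on disjoint balls $B^1,\dots,B^N$. Then
$$
\sum_i\df(E\cup E',B^i)\le2\Lambda\int_{E'\setminus E}|\nabla\eta| .
$$
\end{lemma}

\begin{proof}
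Let $G'$ be obtained from $G=E\cup E'$ by a compactly supported change in each $B^i$. Apply Lemma \ref{basic} to $E$ with $u=\chi_{G'}$, and to $E'$ with $u=\chi_{E\cap E'}$. Adding the results and using (\ref{submodular}), we get
$$
\int\eta\,d\mu_G\le\int\eta\,d\mu_{G'}+2\Lambda\int_{E'\setminus E}|\nabla\eta| .
$$
Now take the infimum over $G'$.
\end{proof}

\begin{lemma}\label{crossing}
Given $h,\theta>0$ and $k\in\Z^n\setminus\{0\}$, there exists $\rho=\rho(g,h,\theta,k)\ge|k|$ with the following property. Let $E$ be a minimizer in $B(x,2\rho)$ which is $(t,h)$-Lipschitz there in a direction $\nu$, where $k\cdot\nu\ge(t+\theta)|k|$. If $x\in(E-k)\setminus E$, then
$$
\df\big(E\cup(E-k),B(x,\rho)\big)\ge1/\rho .
$$
\end{lemma}

\begin{proof}
Suppose not. Take counterexamples $(E_j,x_j,t_j,\nu_j)$ with $\rho=j$. After lattice translations we may assume that $x_j\in[0,1]^n$. A subsequence converges to some $(E,x,t,\nu)$. Here $E$ is a minimizer that is $(t,h)$-Lipschitz in all of $\R^n$, and $k\cdot\nu\ge(t+\theta)|k|$. In particular $t<1$. With $E'=E-k$, we have $x\in\overline{E'}\setminus E$.

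Since the deficits tend to zero, $E\cup E'$ is a minimizer. Let $G$ be its normalized open representative. By (\ref{graph}), each of $E$, $E'$ and $G$ satisfies the hypothesis of Lemma \ref{connected}. So their boundaries are nonempty and connected. Since $\partial G\subset\partial E\cup\partial E'$, (R3) shows that $G=E$ or $G=E'$. That is, $E'\subset E$ or $E\subset E'$.

If $E\subset E'$ and $y\in E$, then $y+ik\in E$ for all $i\ge1$. For large $i$ this contradicts $(y+ik-x)\cdot\nu\le t|y+ik-x|+h$. Hence $E'$ is a proper subset of $E$. By (R3) again, $\overline{E'}\subset E$. This is impossible, since $x\in\overline{E'}\setminus E$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{monotone}.}
If $|k|>h/\theta$, the conclusion follows from (\ref{def-lip}). Only finitely many $k\ne0$ remain, so we fix one. Let $\rho$ be given by Lemma \ref{crossing}, and assume that $R\ge100\rho$. Put
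$$
D=(E-k)\setminus E,\qquad V(r)=|D\cap B_r| .
$$
For $r\le11R/16$, let $N(r)$ be the number of points in a maximal $2\rho$-separated subset of $D\cap B_r$. Then $V(r)\le C\rho^nN(r)$.

By periodicity, $E-k$ is a minimizer in $B_{3R/4}$. Apply Lemma \ref{translate-energy} to the balls of radius $\rho$ around the chosen points. We take $\eta=1$ on $B_{r+\rho}$ and $\eta=0$ outside $B_{r+2\rho}$, with $|\nabla\eta|\le1/\rho$. In view of Lemma \ref{crossing}, this gives
\begin{equation}\label{count}
N(r)\le2\Lambda\big(V(r+2\rho)-V(r)\big).
\end{equation}
Hence $V(r)\le\vartheta V(r+2\rho)$ for some $\vartheta=\vartheta(g,\rho)<1$. Iterating this and using (\ref{count}) once more, we find
$$
N(5R/8)\le2\Lambda\,V(5R/8+2\rho)\le CR^n\vartheta^{\frac R{32\rho}-1}.
$$
For large $R$ the right side is less than $1$. Then $D\cap B_{5R/8}$ is empty.
\qed

\section{Estimates for the non-flat set}

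We say that $E$ is \emph{$\lambda$-flat at $(x,\ell)$} if it is $(0,\lambda\ell/2)$-Lipschitz in $B(x,\ell/2)$ in some direction. Our aim is to count the places where this fails.

\begin{thm}\label{nonflat}
For each $\lambda>0$ there exist $C_\lambda$ and $\ell_\lambda$, depending only on $g$ and $\lambda$, with the following property. Let $E$ be a minimizer in $B_R$, and let $\ell_\lambda\le\ell\le R/100$. Then the set of $x\in\partial E\cap B_{R/2}$ such that $E$ is not $\lambda$-flat at $(x,\ell)$ can be covered by $C_\lambda(R/\ell)^{n-2}$ balls of radius $\ell$.
\end{thm}

With $w=\varphi_\ell*\chi_E$ and $\eta_x(y)=(1-|y-x|/\ell)_+$, define the excess
$$
\mathcal E(x,\ell)=\ell^{1-n}\int\eta_x\,\big(\varphi_\ell*\mu_E-\Phi(\nabla w)\big)\,dy .
$$

\begin{lemma}\label{excess-flat}
For each $\lambda>0$ there exists $\delta=\delta(g,\lambda)>0$ with the following property. If $\ell\ge1/\delta$, $E$ is a minimizer in $B(x,5\ell)$, $x\in\partial E$ and $\mathcal E(x,\ell)\le\delta$, then $E$ is $\lambda$-flat at $(x,\ell)$.
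\end{lemma}

\begin{proof}
Suppose that $(E_j,x_j,\ell_j)$ are counterexamples with $\delta=1/j$. Along a subsequence, the sets $G_j=(E_j-x_j)/\ell_j$ converge in $L^1(B(0,4))$ to a set $G$. The correspondingly rescaled measures $\ell_j^{1-n}\mu_{E_j}$ converge weakly to a measure $\mu$. Applying Lemma \ref{lower} at scale $s\ell_j$, with $s>0$ small, and passing to the limit, we get $\Phi(\varphi_s*D\chi_G)\le\varphi_s*\mu$ in $B(0,3)$. Letting $s\to0$ gives $\Phi(D\chi_G)\le\mu$ there. Hence
$$
\int(1-|y|)_+\big(\varphi*\Phi(D\chi_G)-\Phi(\varphi*D\chi_G)\big)\,dy\le0 .
$$
The integrand is continuous, and it is nonnegative by Jensen's inequality. So it vanishes at $y=0$. That is,
$$
\int\varphi\,\Phi(D\chi_G)=\Phi(q),\qquad\text{where } q=\int\varphi\,D\chi_G .
$$

By (\ref{density}), both $G$ and its complement have positive measure in every ball around $0$. So $q\ne0$. By (\ref{gain}), $D\chi_G=(q/|q|)|D\chi_G|$ in $B(0,1)$. Therefore $G=\{y\cdot\nu<0\}$ in $B(0,1)$, where $\nu=-q/|q|$. By (\ref{density}) again, for large $j$ we have $y\cdot\nu\le\lambda/4$ on $G_j\cap B(0,1/2)$, and $y\cdot\nu\ge-\lambda/4$ on $B(0,1/2)\setminus G_j$. Thus $E_j$ is $\lambda$-flat at $(x_j,\ell_j)$, a contradiction.
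\end{proof}

In the next lemma we average lattice translates of $E$. These are exact minimizers, so the homogenization error is paid only near the selected points.

\begin{lemma}\label{excess-sum}
Let $E$ be a minimizer in $B_R$, and let $\ell_0\le\ell\le R/100$. If $x_1,\dots,x_N\in B_{R/2}$ are $2\ell$-separated, then
$$
\sum_{i=1}^N\mathcal E(x_i,\ell)\le C(R/\ell)^{n-2}+CN\ell^{-1/2}.
$$
\end{lemma}

\begin{proof}
Write $\eta_i=\eta_{x_i}$. For $k\in\Z^n$ let $c_k=\int_{k+[0,1)^n}\varphi_\ell$. Then $\sum c_k=1$, and $c_k=0$ for $|k|>2\ell$. Put
$$
\bar w=\sum_kc_k\chi_{E+k},\qquad\bar\mu=\sum_kc_k\mu_{E+k},
$$
so that $F(x,D\bar w)\le\bar\mu$. By periodicity, $\mu_{E+k}$ is the translate of $\mu_E$ by $k$. Thus $\bar w$ and $\bar\mu$ are obtained from $w$ and $\varphi_\ell*\mu_E$ by rounding the translation variable to a lattice point.

Rounding changes $\chi_E$ only within distance $\sqrt n$ of $\partial E$, and it changes $\eta_i$ by at most $C/\ell$. So (\ref{density}) and (\ref{minkowski}), applied in balls of radius $4\ell$, give
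\begin{equation}\label{rounding}
|\bar w-w|\le\frac C\ell\ \text{ in } B_{3R/4},\qquad
\Big|\int\eta_i\,d\bar\mu-\int\eta_i\,(\varphi_\ell*\mu_E)\Big|\le C\ell^{n-2}.
\end{equation}

Let $u_i$ be the function given by Lemma \ref{upper} for $v=\chi_E$, the cut-off $\eta_i$ and $Z=B(x_i,3\ell)$. The sets $\{\eta_i>0\}$ are disjoint. Define
$$
u=\Big(1-\sum_i\eta_i\Big)\bar w+\sum_i\eta_iu_i .
$$
Then
$$
F(x,Du)\le\Big(1-\sum_i\eta_i\Big)\bar\mu+\sum_i\big(\eta_iF(x,Du_i)+\Lambda|\nabla\eta_i||u_i-\bar w|\big).
$$

Let $\eta$ be a cut-off that equals $1$ on $B_{5R/8}$ and vanishes outside $B_{3R/4}$, with $|\nabla\eta|\le8/R$. Apply Lemma \ref{basic} to each $E+k$ with this $u$ and $\eta$, and average with the weights $c_k$. Where $\nabla\eta\ne0$ we have $u=\bar w$. If $c_k\neq0$, then $\bar w=\chi_{E+k}$ at points farther than $2\ell$ from $\partial E$. So (\ref{minkowski}) gives
$$
\int\eta\,d\bar\mu\le\int\eta\,F(x,Du)+C\ell R^{n-2}.
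$$
Combining the last two displays, and then using Lemma \ref{upper} and (\ref{rounding}), we get
$$
\sum_i\int\eta_i\,(\varphi_\ell*\mu_E)\le\sum_i\int\eta_i\,\Phi(\nabla w)+CN\ell^{n-3/2}+C\ell R^{n-2}.
$$
Divide by $\ell^{n-1}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{nonflat}.}
Let $x_1,\dots,x_N$ be a maximal $2\ell$-separated subset of the set in question. If $\ell_\lambda\ge\max(\ell_0,1/\delta)$, then Lemmas \ref{excess-flat} and \ref{excess-sum} give
$$
N\delta\le C(R/\ell)^{n-2}+CN\ell^{-1/2}.
$$
The last term is absorbed if $\ell_\lambda$ is large. The balls $B(x_i,2\ell)$ cover the set, and each of them is covered by $C$ balls of radius $\ell$.
\qed

\section{Proof of Theorems \ref{main}, \ref{partial}, \ref{bernstein} and \ref{homogenized}}

\noindent{\bf Proof of Theorem \ref{main}.}
We may assume that $t+\theta\le1$. Choose $C$ so that $\lambda=e^{-C/\theta}$ satisfies $\lambda\le\lambda_0/4$ and $C_2/|\log\lambda|\le\theta/2$. By Theorem \ref{large-scale}, $E$ is $(t+\theta/2,\lambda^{-3m})$-Lipschitz in $B_{3R/4}$. If $R$ is large in terms of $g$ and $\theta$, Theorem \ref{monotone} gives (\ref{birkhoff}), even with $B_{5R/8}$ in place of $B_{R/2}$.

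Let $x\in E\cap B_{R/2}$ and $y\in B_{R/2}\setminus E$. For large $r\le R/8$ we have $|E\cap B(x,r)|\ge cr^n$. On the other hand, at most $Cr^{n-1}$ closed unit lattice cubes meet both $B(x,r)$ and $\partial E$. So there is $L_0=L_0(g)$ such that $E\cap B(x,L_0)$ contains a closed lattice cube, and hence a point $\bar x\in\Z^n$. In the same way, there is $\bar y\in\Z^n\cap B(y,L_0)$ with $\bar y\notin E$.

For large $R$ both points lie in $B_{5R/8}$. The monotonicity just proved forces $k=\bar x-\bar y$ to satisfy $k\cdot\nu<(t+\theta)|k|$. Hence
$$
(x-y)\cdot\nu\le(t+\theta)|x-y|+4L_0 .
$$
This proves the theorem with $L=4L_0$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{partial}.}
Let $\lambda$ be as in Theorem \ref{main}, and apply Theorem \ref{nonflat} with $\ell=4r$. The exceptional set is covered by $C_\theta(R/r)^{n-2}$ balls of radius $r$. At any other point $x\in\partial E\cap B_{R/2}$, the set $E$ is $(0,2\lambda r)$-Lipschitz in $B(x,2r)$ in some direction. If $r_\theta$ is large, Theorem \ref{main} applies in this ball with $t=0$.
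\qed

\medskip

\noindent{\bf Proof of Theorem \ref{bernstein}.}
By (\ref{density}), convergence in $L^1_{loc}$ implies that $E$ is $(0,\lambda_jR_j)$-Lipschitz in $B(0,R_j)$ in the direction $\nu$, with $\lambda_j\to0$. Fix $\theta\in(0,1)$, apply Theorem \ref{main} for large $j$, and let $j\to\infty$. We find that $E$ is $(\theta,L)$-Lipschitz in $\R^n$, and that $E-k\subset E$ whenever $k\cdot\nu\ge\theta|k|$.

Since $L$ does not depend on $\theta$, we may let $\theta\to0$. Then $(x-y)\cdot\nu\le L$ for all $x\in E$ and $y\notin E$. As $E$ is open, the theorem holds with $s=\sup_{x\in E}x\cdot\nu$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{homogenized}.}
Theorems \ref{large-scale} and \ref{nonflat} hold for the integrand $F=\Phi$, whose minimizers remain minimizers under dilation. Apply them to the dilates of $G$, and let the dilation factor tend to infinity. We obtain two facts for $0<\lambda\le\lambda_0/4$.

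\begin{enumerate}
\item If $B(x,r)\subset U$ and $G$ is $(0,\lambda r)$-Lipschitz in $B(x,r)$, then $G$ is $(C_2|\log\lambda|^{-1},0)$-Lipschitz in $B(x,3r/4)$, in the same direction.
\item If $B_R\subset U$, the covering estimate of Theorem \ref{nonflat} holds for all $0<\ell\le R/100$.
\end{enumerate}

Let $S$ be the set of points of $\partial G\cap U$ near which $G$ is not a Lipschitz subgraph in any coordinates. It is relatively closed. Fix $\lambda$ with $C_2/|\log\lambda|<1$. By the first fact and (\ref{graph}), if $x\in S$ then $G$ is not $\lambda$-flat at $(x,\ell)$ for any small $\ell$. By the second fact, $S\cap B_{R/2}$ is covered by $C(R/\ell)^{n-2}$ balls of radius $\ell$, for every small $\ell$. Hence $\mathcal H^{n-2}(S\cap B_{R/2})\le CR^{n-2}$.

At a point $x$ of the reduced boundary, the blow-ups of $G$ converge to a half-space. By (\ref{density}), the hypothesis of the first fact holds in the direction $\nu_G(x)$ for every $\lambda$, once $r$ is small. The remaining assertions follow from (\ref{graph}).
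\qed

\section{Appendix: a laminar metric}

We show that Theorem \ref{convexity} is sharp in every dimension. For $n=2$, metrics of this type are discussed in \cite{KlS}.

Let $a(x_n)=(1+\sin^2\pi x_n)^{1/2}$ and $g_{ij}=a^{2/(n-1)}\delta_{ij}$, so that $F(x,p)=a(x_n)|p|$. For $0\le b\le1$ and $0<s\le1$, put
$$
I(b)=\int_0^1\sqrt{a^2-b^2}\,dx_n,\qquad p_s=s\mathbf e_1+\mathbf e_n .
$$
For $b<1$ the field $\sqrt{a^2-b^2}\,\mathbf e_1+b\,\mathbf e_n$ belongs to $\mathcal Z$. Letting $b\to1$ in (C2), we get $\Phi(p_s)\ge1+sI(1)$.

For the upper bound, choose $b\in(0,1)$ so that $\psi'=sb/\sqrt{a^2-b^2}$ has integral $1$ over a period. Then $v=\psi(x_n)-x_n$ is admissible in (\ref{cell}), and
$$
\Phi(p_s)\le\int_0^1a\sqrt{s^2+(\psi')^2}\,dx_n=b+sI(b)\le1+sI(1)+\sqrt{1-b^2}.
$$
The choice of $b$ gives
$$
\frac1s\le\int_0^1\frac{dx_n}{\sqrt{1-b^2+\sin^2\pi x_n}}\le C\log\frac2{1-b^2},
$$
so $1-b^2\le2e^{-c/s}$.

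Now let $s\le1/2$. On the cone spanned by $p_s$ and $p_{2s}$, the norm $\Phi(p)$ differs from the linear function $p\cdot(I(1)\mathbf e_1+\mathbf e_n)$ by at most $Ce^{-c/s}|p|$. The unit vectors $p$ and $q$ along $p_s$ and $p_{2s}$ therefore satisfy $|p-q|\approx s$ and
$$
\Phi(p)+\Phi(q)-\Phi(p+q)\le Ce^{-c/|p-q|}.
$$

\end{document}
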